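# Large deviations for one-dimensional random walk on the simple symmetric exclusion process: zero sets and sharp slow-down

Claude

*Autonomous unpublished manuscript*

**Abstract.** A nearest-neighbor random walk on $\mathbb Z$ is driven by the simple symmetric exclusion process in equilibrium: particles push it to the right and holes push it to the left. Avena, den Hollander and Redig proved large deviation principles for the analogous walk on attractive spin-flip systems. For exclusion they showed that slow-down has a subexponential cost, and they predicted that the annealed rate function, should it exist, vanishes exactly between $0$ and the speed $v$.

We prove the full annealed large deviation principle and confirm this prediction, for all values of the parameters. The annealed probability of a slow-down lies between $e^{-C\sqrt t}$ and $e^{-c\sqrt t}$. The quenched probability is exponentially small, so that the quenched rate function vanishes only at $v$. We also prove the strong law of large numbers, with a continuous speed, at every density, including those where the speed changes sign.

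## 1. Introduction and main results

### 1.1 Random walk driven by simple symmetric exclusion

Let $\xi=(\xi_t)_{t\ge0}$ be the simple symmetric exclusion process on $\{0,1\}^{\mathbb Z}$, in which the states of any two neighboring sites are exchanged at rate $\gamma\in(0,\infty)$. It starts from the Bernoulli product measure $\nu_\rho$ with density $\rho$. Fix
$$0<p_0<\tfrac12<p_1<1 .$$
Given $\xi$, the walk $X=(X_t)_{t\ge0}$ starts at $0$ and jumps
$$x\to x+1\ \text{ at rate } p_{\xi_t(x)},\qquad x\to x-1\ \text{ at rate } 1-p_{\xi_t(x)}. \tag{1.1}$$
Its quenched law is $P^\xi$ and its annealed law is $\mathbb P_\rho$, or simply $\mathbb P$. We write $\mathbb P^\eta$ for the joint law of $\xi$ and $X$ when $\xi_0=\eta$.

After a linear time change, the model of Avena, den Hollander and Redig [2], with jump rates $\alpha>\beta$, is the case $\gamma=1/(\alpha+\beta)$ and $p_1=1-p_0=\alpha/(\alpha+\beta)$.

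### 1.2 Law of large numbers and large deviation principles

**Theorem 1.1 [LLN].** *There is a continuous non-decreasing function $v\colon[0,1]\to\mathbb R$, with $v(0)=2p_0-1<0$ and $v(1)=2p_1-1>0$, such that for every $\rho\in[0,1]$,*
$$\lim_{t\to\infty}t^{-1}X_t=v(\rho)\qquad\mathbb P_\rho\text{-a.s.}$$

In the next three theorems $\rho\in(0,1)$ is arbitrary and $v=v(\rho)$. Our main result is the following large deviation principle (LDP).

**Theorem 1.2 [Annealed LDP].**

*(a) Under $\mathbb P_\rho$, $t^{-1}X_t$ satisfies the LDP with rate $t$ and a convex rate function $I^{\rm ann}\colon\mathbb R\to[0,\infty)$. In particular, for every interval $K$ with non-empty interior,*
$$\lim_{t\to\infty}\frac1t\log\mathbb P_\rho(t^{-1}X_t\in K)=-\inf_{\theta\in K}I^{\rm ann}(\theta).$$

*(b) $I^{\rm ann}(\theta)/|\theta|\to\infty$ as $|\theta|\to\infty$.*

*(c) $I^{\rm ann}(\theta)=0$ if and only if $\theta\in[v\wedge0,\,v\vee0]$.*

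The quenched LDP is known. Campos et al. [8, Theorem 1.1] prove it, with a deterministic, finite, convex and continuous rate function, for walks with rates bounded away from $0$ and $\infty$. They require a stationary shift-invariant Markov environment that is ergodic under the family of space-time shifts. This covers (1.1), because $\xi$ is a factor of an i.i.d. field indexed by $\mathbb Z$. Call their rate function $I^{\rm que}$.

**Theorem 1.3 [No quenched slow-down].** *$I^{\rm que}(\theta)=0$ if and only if $\theta=v$.*

### 1.3 The cost of slow-down

On the flat piece of $I^{\rm ann}$ the correct rate is $\sqrt t$.

**Theorem 1.4 [Sharp slow-down].**

*(a) For every $\varepsilon>0$ there is a $c>0$ such that $\mathbb P_\rho(|t^{-1}X_t-v|>\varepsilon)\le e^{-c\sqrt t}$ for all large $t$.*

*(b) Suppose that $v\ne0$. Let $K$ be a closed interval that does not contain $v$ and whose interior meets $[v\wedge0,\,v\vee0]$. Then there are $c,C\in(0,\infty)$ such that, for all large $t$,*
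$$e^{-C\sqrt t}\le\mathbb P_\rho(t^{-1}X_t\in K)\le e^{-c\sqrt t}.$$

Section 2 constructs $v$ as a limit in probability. Theorem 1.2 is proved in Section 3. Section 4 shows that $v$ is stable under small changes of the density. Theorems 1.1, 1.3 and 1.4 are proved in Section 5.

### 1.4 Discussion

**Literature.** For attractive spin-flip systems, [2] proves a quenched LDP, and an annealed LDP for a restricted class of intervals. The zero sets are identified under fast mixing and small drift. For exclusion, [2] shows that $\mathbb P_\rho(|X_t|\le2\sqrt{t\log t})=e^{o(t)}$. It leaves the LLN and the LDP open, and suggests Theorem 1.2(c) on the basis of simulations. Later work on exclusion falls into three groups.

1. *Large deviations.* The quenched LDP of [8] does not locate the zeros of the rate function. Avena, Jara and Völlering [3] prove an LDP in a different regime, where the exclusion process is sped up relative to the walk by a diverging factor.
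2. *Special parameters.* The LLN was proved for strong drifts in [4], and for large or small $\gamma$ in [14].
3. *General parameters.* The closest works treat the walk that jumps at integer times. Hilário, Kious and Teixeira [13] prove the LLN outside at most two densities, and at the symmetric point $p_1=1-p_0$, $\rho=\frac12$. Conchon-Kerjan, Kious and Rodriguez [10] prove that the speed is strictly increasing, which leaves one critical density. The deviation bounds in these papers are subexponential. The LLN at a general critical density, and continuity of the speed there even in the symmetric case, are posed as open problems in [10, Section 1.2]. The question is raised again in [11].

To our knowledge, Theorems 1.2–1.4 are new in both discrete and continuous time. Theorem 1.1 answers the continuous-time version of the two open problems just mentioned.

**Annealed versus quenched.** In a static i.i.d. environment with drifts of both signs, both rate functions vanish between $0$ and $v$ [9]. In the fast mixing regime of [2], both vanish only at $v$. When $v\ne0$, exclusion resembles the first case under the annealed law and the second under the quenched law.

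**Methods.** We use the following earlier ideas.

- Supermultiplicativity and traps made of vacant intervals come from [2], the latter going back to Arratia [1].
- Lemma 2.1(a) is a form of the lateral decoupling of [13].
- The speeds $v_\pm$ below, and the use of slow trajectories to block fast ones, follow [7, 13].
- The coupling in Lemma 4.2 is that of Baldasso and Teixeira [5]. A version for deterministic initial states is in [10], as is the comparison of mean displacements at doubling times.
- Multiscale control of the density along all paths originates with Kesten and Sidoravicius [15], and was adapted to exclusion by dos Santos [12].

The main new steps are an exponential speed-up bound (Proposition 2.3), a passage from the weak LLN to quantitative ballisticity at the same density (Section 4.2), and a chaining estimate at the sharp rate $\sqrt t$ (Lemma 5.1).

**What is not proved.** We work in continuous time only, and do not transfer the strict monotonicity of [10] to this setting. Thus we only show that $\{\rho:v(\rho)=0\}$ is a closed subinterval of $(0,1)$, possibly a single point. We do not identify the constant in front of $\sqrt t$. Fluctuations at zero speed, studied for other environments in [6], are not addressed.

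## 2. Speed-up and the weak law

Section 2.1 sets up the graphical representation, and Section 2.2 proves two decoupling lemmas. These give the speed-up bound in Section 2.3 and the weak LLN in Section 2.4.

### 2.1 Graphical representation

Put *links* on each edge at Poisson rate $\gamma$, and *rings* on each site at Poisson rate $1$. Each ring carries an independent uniform mark in $[0,1]$. A *line* is a space-time path that crosses every link it meets, and $\xi$ is obtained by carrying the values of $\xi_0$ along the lines.

The *trajectory* from $(x,s)$ moves at each ring $(y,t)$ that it meets: to the right if the mark is at most $p_{\xi_t(y)}$, and to the left otherwise. The walk $X$ is the trajectory from $(0,0)$. Let $\mathcal F_t$ be the history up to time $t$. We use four elementary facts.

- **(F1)** Trajectories merge when they meet, so they stay ordered. Increasing $\xi$ moves them to the right.
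- **(F2)** The jump times and marks of a trajectory form a marked Poisson process of rate $1$, independent of $\xi$ and of the past. The probability of more than $2t$ jumps in time $t$ is at most $e^{-t/4}$.
- **(F3)** A line is a simple symmetric random walk. It travels a distance $w$ within time $h$ with probability at most $2e^{-cw^2/(w+h)}$. Conditionally on all links, $\xi_t$ has law $\nu_\rho$.
- **(F4)** *Reflection:* $-X$ is a walk of the same type, with parameters $(1-p_1,1-p_0,1-\rho)$ in place of $(p_0,p_1,\rho)$.

An event is *supported* by a space-time set if it is determined by the values of $\xi$ and the marked rings in that set. A quantity is *negligible* in $L$ if it is $O(L^{-k})$ for every $k$. By (F2) and Cauchy–Schwarz, events of negligible probability contribute negligibly to mean displacements over times polynomial in $L$. Constants $c,C\in(0,\infty)$ may change from line to line.

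### 2.2 Two lemmas

Put $\operatorname{err}(w,h)=C(1+h)e^{-cw^2/(w+h)}$, with suitable constants depending only on $\gamma$. For fixed $a<2$, this is negligible in $w$, uniformly in $h\le w^a$.

**Lemma 2.1.** *Let $w\ge1$.*

*(a) Let $I_1,\dots,I_k$ be intervals, possibly infinite, at mutual distances at least $w$. If $A_j$ is supported by $I_j\times[0,h]$, then*
$$\Big|\mathbb P\Big(\bigcap_jA_j\Big)-\prod_j\mathbb P(A_j)\Big|\le2k\operatorname{err}(w,h).$$

*(b) Let $\rho\in(0,1)$ and $|\rho'-\rho|\le2w^{-1/2}$. If $A$ is supported by $I\times[0,h]$, where $I$ is an interval of at most $6w$ sites, then*
$$\mathbb P_{\rho'}(A)\le C(\rho)\,[\mathbb P_\rho(A)+\operatorname{err}(w,h)]^{1/2}.$$

*Proof.* Let $\hat I_j$ be the set of sites at distance less than $w/2$ from $I_j$. Define $\hat A_j$ like $A_j$, but using only the links inside $\hat I_j$. The events $\hat A_j$ are independent.

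If $A_j$ and $\hat A_j$ differ, then some line enters $\hat I_j$ through a boundary link and reaches $I_j$ by time $h$. The mean number of boundary links is at most $2\gamma h$, so (F3) gives $\mathbb P(A_j\triangle\hat A_j)\le\operatorname{err}(w,h)$. This proves (a).

In (b), $\hat A$ depends on $N\le7w$ initial values. On $N$ sites, the density of $\nu_{\rho'}$ with respect to $\nu_\rho$ has second moment
$$\Big(1+\frac{(\rho'-\rho)^2}{\rho(1-\rho)}\Big)^N\le C(\rho).$$
Now apply Cauchy–Schwarz. ∎

The next lemma replaces the additive error by an exponential bound, for boxes that move to the right at a positive speed.

**Lemma 2.2.** *For all $\theta,\varepsilon,b>0$ there are $\pi_0>0$ and $L_0<\infty$, independent of $\rho$, with the following property. Let $L\ge L_0$. Let $A$ be determined by $\xi_0$ on $[-3L,3L]$ and by the links and rings during $[0,L]$, and suppose that $\mathbb P(A)\le\pi_0$. Let $y_0,\dots,y_{n-1}$ be integers with $y_{k+1}-y_k\ge\theta L$, and let $A_k$ be the shift of $A$ by $(y_k,kL)$. Then*
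$$\mathbb P(\text{at least $\varepsilon n$ of the $A_k$ occur})\le e^{-bn}.$$

*Proof.* Put $I_k=[y_k-3L,y_k+3L]$ and $m=\lceil12/\theta\rceil$. For $k-j\ge m$, let $E_{jk}$ be the event that some line is in $I_j$ at time $jL$ and in $I_k$ at time $kL$. These two intervals are at distance at least $\theta L(k-j)/2$. Hence, for large $L$,
$$\mathbb P(E_{jk})\le e^{-cL(k-j)},\qquad c=c(\theta,\gamma).$$
Call $k$ *old* if $E_{jk}$ occurs for some $j\le k-m$.

Choose the largest old $k$ and a corresponding $j$. Then choose the largest old $k'\le j$ and a corresponding $j'$, and so on. The intervals $(j,k],(j',k'],\dots$ are disjoint and cover all old indices. There are at most $4^n$ families of disjoint intervals. For each family the events $E_{jk}$ are independent, because they use links in disjoint time intervals. Therefore
$$\mathbb P(\text{at least $\varepsilon n/2$ indices are old})\le4^ne^{-cL\varepsilon n/2}. \tag{2.1}$$

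Suppose that fewer than $\varepsilon n/2$ indices are old and that at least $\varepsilon n$ of the $A_k$ occur. Then some residue class modulo $m$ contains a set $S$ of at least $\varepsilon n/(2m)$ indices, none of them old, such that $A_k$ occurs for all $k\in S$.

Fix $S$ and condition on all links. If no index in $S$ is old, then the restrictions of $\xi_{kL}$ to $I_k$, $k\in S$, come from disjoint sets of initial sites. So the $A_k$, $k\in S$, are conditionally independent. By (F3), the conditional probability $g_k$ of $A_k$ depends only on the links during $[kL,(k+1)L]$. Thus
$$\mathbb P(A_k\text{ occurs and $k$ is not old, for all }k\in S)\le\mathbb E\prod_{k\in S}g_k=\mathbb P(A)^{|S|}.$$
The sum over $S$ is at most $2^n\pi_0^{\varepsilon n/(2m)}$. Add (2.1), and take $\pi_0$ small and $L_0$ large. ∎

### 2.3 Speed-up is exponentially costly

Let $M_t=\max_{s\le t}X_s$ and
$$v_+=v_+(\rho)=\inf\Big\{\theta>0:\ \liminf_{L\to\infty}\mathbb P_\rho(M_L\ge\theta L)=0\Big\}\in[0,1]. \tag{2.2}$$
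Define $v_-\in[-1,0]$ by letting $-v_-$ be the same quantity for $-X$.

**Proposition 2.3.** *For every $\theta'>v_+(\rho)$ there are $c,C$ such that $\mathbb P_{\rho'}(M_t\ge\theta't)\le Ce^{-ct}$ for all $t$ and all $\rho'$ in a neighborhood of $\rho$.*

*Proof.* Choose $\theta\in(v_+,\theta')$. Put $\varepsilon=(\theta'-\theta)/4$ and $B=1+4/\theta$, and take $\pi_0,L_0$ from Lemma 2.2 with $b=B+1$.

Let $A$ be the event that $M_L\ge\theta L$ holds after $\xi_0$ is replaced by $1$ outside $[-3L,3L]$. By (F1), $A\supset\{M_L\ge\theta L\}$. By (F2) and (F3), the difference has probability $o(1)$ as $L\to\infty$. So we can fix $L\ge\max\{L_0,3/\varepsilon,1\}$ with $\mathbb P_\rho(A)<\pi_0$. Since $\mathbb P_{\rho'}(A)$ is a polynomial in $\rho'$, the same inequality holds for $\rho'$ near $\rho$. We work under such a $\mathbb P_{\rho'}$.

Put $\ell=\lceil\theta L\rceil$ and $y_0=0$. Given $y_k$, run the trajectory from $(y_k,kL)$ for time $L$. Let $D_k\ge0$ be its maximal displacement to the right and $N_k$ its number of jumps. Set
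$$y_{k+1}=y_k+\ell\,(1+\lfloor D_k/\ell\rfloor).$$
By (F1), $M_{nL}\le y_n$. The $N_k$ are i.i.d. Poisson with mean $L$. The exponential Chebyshev inequality and a union bound show that, outside an event of probability $2^ne^{-2n}$,
$$\sum_{k\in S}N_k\le2L|S|+2n\qquad\text{for all }S\subset\{0,\dots,n-1\}. \tag{2.3}$$

Take $S=\{k<n:D_k\ge\ell\}$. On (2.3),
$$y_n\le n\ell+2L|S|+2n\le Bn\ell,$$
so the increasing sequence $(y_k/\ell)_{k\le n}$ has at most $2^{Bn}$ possible values. Applying Lemma 2.2 to each of them, we find that (2.3) and $|S|\ge\varepsilon n$ occur together with probability at most $2^{Bn}e^{-(B+1)n}\le e^{-n}$.

If (2.3) holds and $|S|<\varepsilon n$, then $M_{nL}\le n(\theta L+3+2\varepsilon L)\le(\theta'-\varepsilon)nL$. Take $n=\lceil t/L\rceil$ to conclude. ∎

### 2.4 Weak law of large numbers

**Proposition 2.4.** *For every $\rho$ there is a $v=v(\rho)$ such that $X_t/t\to v$ in probability. Moreover, $v_+=v\vee0$ and $v_-=v\wedge0$.*

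*Proof.* If $v_+=v_-=0$, use Proposition 2.3 and (F4). By (F4) it remains to show that $v_+>0$ implies $X_t/t\to v_+$ in probability. This also shows that $v_+$ and $v_-$ cannot both be non-zero.

Suppose that $v_+>0$ and that convergence fails. By Proposition 2.3 and (F2), there are $\varepsilon\in(0,v_+)$, $\pi>0$ and a sequence $L\to\infty$ along which the probability of
$$A=\Big\{X_L\le(v_+-\varepsilon)L,\ \max_{s\le L}|X_s|\le2L\Big\}$$
tends to $\pi$. Put $m=\lceil6/v_+\rceil$, $\kappa=\varepsilon\pi/(8m)$ and $\theta=v_++\kappa$. Fix an integer $n\ge8/\pi$. Define
$$y_0=0,\qquad y_{k+1}=y_k+\theta mL-\varepsilon L\chi_k,$$
where $\chi_k$ is the indicator of $A$ shifted by $(\lfloor y_k\rfloor,kmL)$.

Each possible value of $(\chi_0,\dots,\chi_{n-1})$ determines the $y_k$, and always $y_{k+1}-y_k\ge5L$. So Lemma 2.1(a) shows that $(\chi_k)_{k<n}$ converges in law to an i.i.d. Bernoulli$(\pi)$ vector.

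Let $y$ range over the at most $2^n$ possible values of $y_k$. By Proposition 2.3, with probability tending to one, the following hold for all such $y$ and all $k<n$:

- the trajectory from $(\lfloor y\rfloor,kmL)$ never advances more than $\theta mL$ within time $mL$;
- the trajectory from $(\lfloor y+(v_+-\varepsilon)L\rfloor,(km+1)L)$ never advances more than $\theta(m-1)L$ within time $(m-1)L$.

On this event, (F1) and induction give $X_{kmL}\le y_k$ for all $k\le n$, and $M_{nmL}\le y_n+\varepsilon L$. If also $\sum_k\chi_k\ge\pi n/2$, then
$$M_{nmL}\le\theta nmL-\varepsilon L(\pi n/2-1)\le(v_+-2\kappa)nmL.$$
Consequently
$$\liminf_{t\to\infty}\mathbb P\big(M_t\ge(v_+-\kappa)t\big)\le P\big(\mathrm{Bin}(n,\pi)<\pi n/2\big).$$
Letting $n\to\infty$ contradicts (2.2), because $v_+-\kappa>0$. ∎

For $w\in\mathbb N$, a *backward crossing* of $[x,x+w]$ is a piece of a trajectory that runs from $x+w$ to $x$ inside this interval. Let $\mathsf B(w,h)$ be the probability that $[0,w]$ has a backward crossing during $[0,h]$.

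Such a crossing leaves $w$ at a ring. Summing over these rings gives $\mathsf B(w,h)\le h\,\mathbb P(\min_{s\le h}X_s\le1-w)$. Hence, by Propositions 2.3–2.4 and (F4),
$$v\ge0\quad\Longrightarrow\quad\mathsf B(w,Aw)\le C(A)\,e^{-c(A)w}\quad\text{for every fixed }A>0. \tag{2.4}$$

## 3. Proof of Theorem 1.2

Section 3.1 proves a supermultiplicative inequality and a lower bound on the flat piece. Section 3.2 combines them with the results of Section 2. Throughout, $\rho\in(0,1)$.

### 3.1 Two lemmas

The proof in [2] uses the space-time FKG property of attractive spin-flip systems. For exclusion it is enough to have positive correlations between disjoint time intervals, and these follow by conditioning on the links and rings.

**Lemma 3.1.** *For all $x,y\in\mathbb Z$ and $s,t>0$,*
$$\mathbb P(X_{s+t}\ge x+y)\ge\mathbb P(X_s\ge x)\,\mathbb P(X_t\ge y).$$

*Proof.* Let $A=\{X_s\ge x\}$. Let $A'$ be the event that the trajectory from $(x,s)$ is in $[x+y,\infty)$ at time $s+t$. By (F1), $A\cap A'\subset\{X_{s+t}\ge x+y\}$.

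Let $\mathcal G$ be generated by all links and marked rings. Given $\mathcal G$, both events are increasing in $\xi_0$. Increasing events are positively correlated under a product measure (Harris' inequality), so
$$\mathbb P(A\cap A'\mid\mathcal G)\ge\mathbb P(A\mid\mathcal G)\,\mathbb P(A'\mid\mathcal G).$$
The first factor depends only on the links and rings up to time $s$. Since $\xi_s$ has law $\nu_\rho$ given $\mathcal G$, the second depends only on those after time $s$. The two factors are therefore independent, and taking expectations proves the claim. ∎

**Lemma 3.2.** *There is a $C$ such that, for all $\theta\in[v_-,v_+]$ and $\varepsilon>0$,*
$$\mathbb P(|X_t-\theta t|\le\varepsilon t)\ge e^{-C\sqrt t}\qquad\text{for all large }t.$$

*Proof.* For $\theta=v$ use Proposition 2.4. Otherwise, by (F4), we may assume that $0\le\theta<v$. Put $x=\lfloor\theta t\rfloor$, $w=\lfloor\varepsilon t/4\rfloor$ and $Q=[x+w,\,x+w+\lceil\sqrt t\rceil]$.

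Let $N$ be the number of lines that visit $Q$ during $[0,t]$, and let $\mathcal R_t$ be the range up to time $t$ of the line from the origin. Since $Q$ and $\mathcal R_t$ are intervals,
$$\mathbb EN=\sum_y\mathbb P\big((y+\mathcal R_t)\cap Q\neq\emptyset\big)\le|Q|+\mathbb E|\mathcal R_t|\le C\sqrt t.$$
By Jensen's inequality, $Q$ is vacant throughout $[0,t]$ with probability $\mathbb E(1-\rho)^N\ge e^{-C\sqrt t}$.

Condition on such an environment. Summing over the rings at the left end of $Q$ and using the gambler's ruin formula, we see that some trajectory crosses $Q$ from left to right during $[0,t]$ with probability at most
$$t\Big(\frac{p_0}{1-p_0}\Big)^{\sqrt t-1}\le\frac12 .$$
Hence the event $A$ that there is no such crossing has $\mathbb P(A)\ge\frac12e^{-C\sqrt t}$.

The event $A$ is supported by $Q\times[0,t]$. The event $A'=\{M_t\ge x\}$ is supported by $(-\infty,x]\times[0,t]$, and $\mathbb P(A')\to1$. If both occur and $[x-w,x]$ has no backward crossing during $[0,t]$, then $x-w\le X_t\le\max Q$. Thus, by Lemma 2.1(a),
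$$\mathbb P(|X_t-\theta t|\le\varepsilon t)\ge\mathbb P(A)\mathbb P(A')-4\operatorname{err}(w,t)-\mathsf B(w,t).$$
The last two terms are exponentially small in $t$, the second by (2.4). ∎

### 3.2 Annealed LDP

By Lemma 3.1, $t\mapsto-\log\mathbb P(X_t\ge\theta t)$ is subadditive. It is bounded on compact subsets of $(0,\infty)$, because the jump rates are bounded away from $0$ and $\infty$. Hence
$$J^+(\theta)=-\lim_{t\to\infty}\frac1t\log\mathbb P(X_t\ge\theta t)$$
exists, is finite and is non-decreasing in $\theta$. Applying Lemma 3.1 with times $\lambda t$ and $(1-\lambda)t$ shows that $J^+$ is convex, and so continuous.

By Lemma 3.2, $J^+=0$ on $(-\infty,v_+]$. By Proposition 2.3, $J^+>0$ on $(v_+,\infty)$. Convexity then makes $J^+$ strictly increasing on $[v_+,\infty)$. By (F2), $J^+(\theta)\ge\theta\log\theta-\theta+1$ for $\theta\ge1$.

Reflection gives the corresponding statements for the decay rate $J^-(\theta)$ of $\mathbb P(X_t\le\theta t)$. So
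$$I^{\rm ann}=\max\{J^+,J^-\}$$
is finite and convex, and satisfies (b) and (c).

*Upper bound.* Let $F$ be closed. If $F$ meets $[v_-,v_+]$, there is nothing to prove. Otherwise, cover $F$ by at most two half-lines, starting at the points of $F$ nearest to $[v_-,v_+]$ on either side, and use the definition of $J^\pm$.

*Lower bound.* For $\theta>v_+$ and $\varepsilon>0$ we have $J^+(\theta+\varepsilon)>J^+(\theta)$. Therefore
$$\mathbb P\big(\theta\le t^{-1}X_t<\theta+\varepsilon\big)=e^{-tI^{\rm ann}(\theta)+o(t)}.$$
The case $\theta<v_-$ is symmetric, and Lemma 3.2 covers $\theta\in[v_-,v_+]$.

This proves the LDP. The statement about intervals follows because $I^{\rm ann}$ is continuous. ∎

## 4. Stability of the speed

Section 4.1 shows that the environment forgets its past at the price of a small change of density. Section 4.2 shows that a positive speed in the weak LLN forces a superpolynomial ballisticity estimate. Section 4.3 deduces that small changes of density hardly affect the mean displacement.

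### 4.1 Two lemmas on the exclusion process

Let $q_s$ be the transition kernel of a line. Then $\mathbb E^\eta\xi_s(x)=(q_s*\eta)(x)$ and $\sum_xq_s(x)^2\le Cs^{-1/2}$.

**Lemma 4.1.** *For all $\eta$, $s\ge0$, $\lambda\in\mathbb R$ and summable $a\colon\mathbb Z\to[0,\infty)$,*
$$\mathbb E^\eta\exp\Big(\lambda\sum_xa(x)\big[\xi_s(x)-(q_s*\eta)(x)\big]\Big)\le\exp\Big(\frac{\lambda^2}8\sum_xa(x)^2\Big).$$
*The same bound holds under $\mathbb P_\rho$, with $\rho$ in place of $q_s*\eta$.*

*Proof.* Duality and Liggett's comparison inequality [16, Theorem VIII.1.1 and Proposition VIII.1.7] give
$$\mathbb E^\eta\prod_{x\in F}\xi_s(x)\le\prod_{x\in F}\mathbb E^\eta\xi_s(x)\qquad\text{for finite }F\subset\mathbb Z.$$
For $\lambda\ge0$, expand $\prod_x[1+(e^{\lambda a(x)}-1)\xi_s(x)]$. This bounds the expectation by that for independent Bernoulli variables with the same means, to which Hoeffding's lemma applies. For $\lambda<0$ use $1-\xi$. Under $\mathbb P_\rho$ the variables are already independent. ∎

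**Lemma 4.2.** *Let $\tau\le R\le\tau^3$, $\delta\ge\tau^{-0.24}$ and $\rho'\in[0,1]$. Suppose that $q_\tau*\eta\ge\rho'+\delta$ on $[-3R,3R]$. Then $\xi$, started from $\eta$, can be coupled with an exclusion process $\zeta$ in equilibrium at density $\rho'$ so that*
$$\xi\ge\zeta\quad\text{on }[-R,R]\times[2\tau,2\tau+R]$$
*outside an event whose probability is negligible in $\tau$, uniformly in $R,\delta,\rho',\eta$.*

*Proof.* Start $\zeta$ at time $\tau$ from $\nu_{\rho'}$, independently of $\xi$. Particles of both processes follow their lines. Put $\ell=\lfloor\tau^{0.49}\rfloor$. Divide $\mathbb Z$ into cells of $\ell$ sites, and fit $\lfloor\tau/\ell^2\rfloor$ consecutive rounds of duration $\ell^2$ into $[\tau,2\tau]$.

Initially all particles are unpaired. At the start of a round, consider each cell in which $\xi$ has at least as many particles as $\zeta$. Give its unpaired $\zeta$-particles distinct unpaired $\xi$-particles of the same cell as partners for this round. As soon as two partners share a site, they become a *pair* forever.

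Until time $2\tau$, let $\zeta$ use the links of $\xi$ on edges adjacent to a site holding a pair, and an independent family of links elsewhere. After time $2\tau$, let it use the links of $\xi$ everywhere. The choice is predictable, so $\zeta$ is an exclusion process. Pairs stay together.

Two partners at different sites cannot jump simultaneously, because neither of their sites holds a pair. Until they meet, their difference is therefore a simple symmetric random walk started within distance $\ell$ of $0$. So they meet during the round with conditional probability at least $c>0$.

For $s\in[\tau,2\tau]$ and $|x|\le2R+\ell$, (F3) gives
$$(q_s*\eta)(x)=(q_{s-\tau}*q_\tau*\eta)(x)\ge\rho'+2\delta/3$$
when $\tau$ is large. By Lemma 4.1, a given cell meeting $[-2R,2R]$ has fewer $\xi$-particles than $\zeta$-particles at the start of a given round with probability at most $2e^{-c\delta^2\ell}$. This is negligible, and there are polynomially many such cells and rounds.

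Also $(1-c)^{\lfloor\tau/\ell^2\rfloor}$ is negligible. So, up to a negligible probability, every $\zeta$-particle that stays in $[-2R,2R]$ during $[\tau,2\tau]$ is paired by time $2\tau$. As in the proof of Lemma 2.1, the probability that any other $\zeta$-particle visits $[-R,R]$ during $[2\tau,2\tau+R]$ is negligible. ∎

### 4.2 Walls and backtracking

In this subsection $\rho\in(0,1)$ and $v=v(\rho)>0$. A *wall* in $I\times[s,t]$ is a trajectory that stays in $I$ during all of $[s,t]$. Let $\mathsf W(w,h)$ be the probability that $[0,w]\times[0,h]$ contains a wall.

A single wall blocks every trajectory to its left. This turns the qualitative weak LLN into a quantitative bound.

**Lemma 4.3.** *Let $1<a<2$.*

*(a) There is a $C$ such that $\mathsf W(w,h)\le Cw/h$ whenever $h\le w^a$.*

*(b) $\mathsf B(w,w^a)$ is negligible in $w$.*

*Proof.* (a) We may assume that $h/w$ is large, and then $w$ is large too. Put $k=\lfloor vh/(4w)\rfloor$. If one of the boxes $[2jw,(2j+1)w]\times[0,h]$, $0\le j<k$, contains a wall, then $X_h\le vh/2$ by (F1). Hence, by Lemma 2.1(a) and Proposition 2.4,
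$$[1-\mathsf W(w,h)]^k\ge\mathbb P(X_h>vh/2)-2k\operatorname{err}(w,h)\ge\tfrac12 .$$
Thus $\mathsf W(w,h)\le(\log2)/k$.

(b) Consider a backward crossing of $[0,3w]$ during $[0,9h]$.

- If it lasts at most $h/2$, then it lies in one of the $18$ time windows $[jh/2,jh/2+h]$, $0\le j<18$. In that window it crosses both $[2w,3w]$ and $[0,w]$.
- If it lasts longer, then it gives a wall in one of the $36$ boxes $[0,3w]\times[jh/4,(j+1)h/4]$, $0\le j<36$.

By (a) and Lemma 2.1(a), there is therefore a $C_1$ such that
$$\mathsf B(3w,9h)\le18\,\mathsf B(w,h)^2+C_1w/h\qquad\text{whenever }h\le w^a. \tag{4.1}$$

Put $A=72C_1$. By (2.4), we can choose $w_0$ such that $Aw_0\le w_0^a$ and $\mathsf B(w_0,Aw_0)\le1/36$. Let $w_j=3^jw_0$ and $h_j=3^{aj}Aw_0$. Then $Aw_j\le h_j\le w_j^a$ and $h_{j+1}\le9h_j$. Induction in (4.1) gives $\mathsf B(w_j,h_j)\le1/36$ for all $j$.

Since $\mathsf B$ is non-increasing in $w$ and non-decreasing in $h$, we get $\mathsf B(w,cw^a)\le1/36$ for all large $w$. As $a$ was arbitrary, for every $a'<2$ we have $\mathsf B(w,w^{a'})\le1/36$ for all large $w$.

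Finally, take $a'\in(a,2)$ and $w'=\lceil w^{a/a'}\rceil$. A backward crossing of $[0,w]$ crosses $k=\lfloor w/(2w')\rfloor$ fixed intervals of length $w'$ at mutual distances at least $w'$. Hence
$$\mathsf B(w,w^a)\le36^{-k}+2k\operatorname{err}(w',w^a),$$
which is negligible. ∎

**Proposition 4.4.** *$\mathbb P_\rho(X_u\le0)$ is negligible in $u$.*

*Proof.* Put
$$w=\lfloor u^{1/2.2}\rfloor,\quad n=\lfloor w^{0.3}\rfloor,\quad m=\lfloor w^{0.2}\rfloor,\quad h=u/n\sim w^{1.9},\quad\tau=mh\sim w^{2.1},\quad\delta=w^{-1/2}.$$
Say that $(x,s)$ *succeeds* if the trajectory from $(x,s)$ reaches $x+4w$ within time $h$ and before visiting $x-w$. Otherwise it *fails*.

Failure is decreasing in $\xi$ and is supported by $[x-w,x+4w]\times[s,s+h]$. By Lemma 4.3, its probability at density $\rho$ is at most
$$\mathsf B(w,h)+\mathsf W(5w,h)\le Cw^{-0.9}.$$
By Lemma 2.1(b), its probability at density $\rho-2\delta$ is at most $Cw^{-0.45}$.

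For $0\le k<n$, let $\chi_k$ be the indicator that $(jw,kh)$ fails for some integer $|j|\le3n$. For $2m\le k<n$, let
$$H_k=\big\{q_\tau*\xi_{(k-2m)h}\ge\rho-\delta\text{ on }[-3\tau,3\tau]\big\}.$$
By Lemma 4.1, $\mathbb P(H_k^c)\le C\tau e^{-c\delta^2\sqrt\tau}$, which is negligible. Apply Lemma 4.2 at time $(k-2m)h$, with $R=\tau$ and $\rho'=\rho-2\delta$. For large $u$ it gives
$$\mathbb E\big[\chi_k1_{H_k}\mid\mathcal F_{(k-2m)h}\big]\le Cnw^{-0.45}\le\tfrac18 .$$

The variable $\chi_k1_{H_k}$ is $\mathcal F_{(k+1)h}$-measurable. Split $\{2m,\dots,n-1\}$ into residue classes modulo $2m+1$. Each class has at least $cw^{0.1}$ elements. By the Azuma–Hoeffding inequality, the average of $\chi_k1_{H_k}$ over each class is at most $\frac14$, up to a negligible probability. So, up to a negligible probability,
$$\sum_{k<n}\chi_k\le2m+n/4\le n/2 .$$

By Lemma 4.3(b), we may also assume that no interval $[jw,(j+1)w]$ with $|j|\le3n+3$ has a backward crossing during any $[kh,(k+1)h]$ with $k<n$. Then the trajectory from $(jw,kh)$, $|j|\le3n$, has displacement at least $3w-4w\chi_k$ after time $h$. By (F1) and induction,
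$$X_u\ge\sum_{k<n}(3w-4w\chi_k)\ge nw>0 .\qquad∎$$

### 4.3 Small changes of the density

**Proposition 4.5.** *For every $\rho\in[0,1]$ and $a\in(0,1)$,*
$$\lim_{L\to\infty}\ \sup_{|\rho'-\rho|\le L^{-a}}\big|L^{-1}\mathbb E_{\rho'}X_L-v(\rho)\big|=0 .$$

*Proof.* By (F4) it suffices to prove that $\mathbb E_{\rho'}X_L\ge(v-o(1))L$, where $v=v(\rho)$. All estimates below are uniform in $\rho'$. There are three cases.

**1. $v\le0$.** Then $v=v_-$, and the claim follows from the reflected form of Proposition 2.3. This case includes $\rho=0$.

**2. $v>0$ and $\rho<1$.** Put $u=L^{a/20}$. Proposition 4.4, Lemma 2.1(b) with $w=h=u$, and (F2) show that $\mathbb P_{\rho'}(X_u\le0)$ is negligible in $L$.

Let $G$ be the event that every trajectory from a point $(x,ku)$, with integers $|x|\le L^2$ and $0\le k\le L^2$, makes at most $2u$ jumps in time $u$ and ends strictly to the right of $x$. Then $\mathbb P_{\rho'}(G^c)$ is negligible.

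Write $f(t)=\mathbb E_{\rho'}X_t$. By (F2), $f$ is $1$-Lipschitz. We claim that, for large $L$,
$$f(2t)\ge2f(t)-2t^{4/5}\qquad\text{for }\tfrac12L^{a/2}\le t\le L. \tag{4.2}$$

Put $r=\lceil t^{2/3}\rceil$ and $s=(\lfloor t/u\rfloor+4r)u$. Since $u\le(2t)^{1/10}$, we have $4u\le r$ and $t\le s\le t+t^{4/5}$. On $G$,
$$M_t\le X_t+4u\le X_t+r,\qquad X_s\ge X_t-2u+4r\ge X_t+3r.$$
Let $Y$ be the displacement after time $t$ of the trajectory from $(X_t+3r,s)$. On $G$ this trajectory stays in $[X_t+2r,\infty)$ during that time, and $X_{s+t}\ge X_t+Y$ by (F1).

For integers $|x|,|y|\le2t$, the event $\{X_t=x,\,Y=y\}$ therefore agrees on $G$ with the intersection of the following two events:

- $X_t=x$ and $M_t\le x+r$;
- the trajectory from $(x+3r,s)$ stays in $[x+2r,\infty)$ for time $t$, and has displacement $y$.

These are supported by $(-\infty,x+r]\times[0,3t]$ and $[x+2r,\infty)\times[0,3t]$. Up to negligible errors, their probabilities are $\mathbb P_{\rho'}(X_t=x)$ and $\mathbb P_{\rho'}(X_t=y)$.

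Since $\operatorname{err}(r,3t)$ is negligible, Lemma 2.1(a) and summation over $x,y$ show that $\mathbb E_{\rho'}Y-f(t)$ is negligible. Hence $f(s+t)\ge2f(t)-1$, and (4.2) follows.

Choose $j$ so that $\ell=2^{-j}L\in[\frac12L^{a/2},L^{a/2}]$. Iterating (4.2) gives
$$f(L)/L\ge f(\ell)/\ell-C\ell^{-1/5}.$$
The measures $\nu_\rho$ and $\nu_{\rho'}$ can be coupled to agree on $[-3\ell,3\ell]$ with probability at least $1-7\ell L^{-a}\to1$. By (F2), (F3) and Proposition 2.4, it follows that $f(\ell)/\ell\to v$.

**3. $\rho=1$.** Here $v=2p_1-1>0$. Put $N_0=\lceil6/a\rceil$. We first show that
$$\mathbb E^\eta X_u\ge vu-C\qquad\text{for all $u$, if $\eta$ has at most $N_0$ vacant sites.} \tag{4.3}$$

Let $Y$ use the jump times and marks of $X$, but jump to the right whenever the mark is at most $p_1$. Then $Y$ is independent of $\xi$ and has drift $v$. Call a jump a *mistake* if $X$ and $Y$ move in opposite directions.

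Given $\xi$ and $Y$, there is never a mistake with probability $(p_0/p_1)^N$, where $N$ counts the right jumps of $Y$ from vacant sites. The difference between $Y$ and a line is a transient random walk, so $\mathbb E^\eta N\le CN_0$. By Jensen's inequality, the probability of no mistake is at least some $c>0$, uniformly in $\eta$. By the strong Markov property, the mean number of mistakes is at most $1/c$. This proves (4.3).

Now divide $[0,L]$ into equal time intervals of length $u\sim L^{a/2}$. At the start of a given one, the probability that some $[x-3u,x+3u]$ with $|x|\le2L$ has more than $N_0$ vacant sites is at most
$$5L\,(7uL^{-a})^{N_0}=o(1).$$
Vacant sites at distance more than $3u$ from the walk change its mean displacement in time $u$ negligibly. So (4.3) shows that the mean displacement in each time interval is at least $(v-o(1))u$. ∎

## 5. Proofs of Theorems 1.1, 1.3 and 1.4

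Section 5.1 shows that the local density is close to $\rho$ along most of every path with a bounded average speed. Section 5.2 deduces exponential concentration of the walk in such environments, and Section 5.3 completes the proofs.

### 5.1 The density along all paths

Let $L\ge10$ be an integer, and put
$$\tau=L^{1/2},\qquad\delta=L^{-1/10}.$$
Under $\mathbb P_\rho$, call $(x,k)$ *bad* if $|(q_\tau*\xi_{kL})(y)-\rho|>\delta$ for some $y$ with $|y-x|\le9L$. Call an integer sequence $(x_0,\dots,x_n)$ *admissible* if $x_0=0$ and $\sum_k|x_{k+1}-x_k|\le2nL$.

**Lemma 5.1.** *For every $\varepsilon>0$ there is an $L_0$, independent of $\rho$, such that the following holds for $L\ge L_0$ and $n\ge1$. Let $G_n$ be the event that, for every admissible sequence, $(x_k,k)$ is bad for at most $\varepsilon n$ indices $k<n$. Then*
$$\mathbb P_\rho(G_n^c)\le(1+\log_2n)\,e^{-\sqrt n}.$$

*Proof.* Extend $\xi$ and its filtration to negative times by stationarity. Constants in this proof depend only on $\gamma$.

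**1. Decomposition into scales.** Put $J=\lfloor\log_2n\rfloor$. For $0\le j\le J$, let
$$U_j(y,k)=\big(q_{\tau+(2^j-1)L}*\xi_{(k-2^j+1)L}\big)(y)-\rho .$$
Put $\Delta_j=U_j-U_{j+1}$ for $j<J$, and $\Delta_J=U_J$. Then
$$(q_\tau*\xi_{kL})(y)-\rho=U_0(y,k)=\sum_{j\le J}\Delta_j(y,k).$$

For $j<J$, $U_{j+1}(y,k)$ is the conditional mean of $U_j(y,k)$ given $\mathcal F_{(k-2^{j+1}+1)L}$. Since $\tau+(2^j-1)L\ge2^j\tau$, Lemma 4.1 gives
$$\mathbb E\big[e^{\lambda\Delta_j(y,k)}\mid\mathcal F_{(k-2^{j+1}+1)L}\big]\le e^{\lambda^2\sigma_j^2},\qquad\sigma_j=C2^{-j/4}L^{-1/8}. \tag{5.1}$$
For $j=J$ the same bound holds without conditioning.

**2. One scale.** Put $s_j=2^jL$ and $N_j=\lceil n/2^j\rceil\le2n/2^j$. For $0\le i<N_j$, define
$$Z_j(i,z)=\max\big\{|\Delta_j(y,k)|:\ \lfloor k/2^j\rfloor=i,\ |y-z|\le2s_j^2\big\}.$$
This variable is $\mathcal F_{is_j}$-measurable, and it is a maximum of at most $s_j^3$ variables $\pm\Delta_j(y,k)$. For $j<J$ and $\lambda>0$, (5.1) therefore gives
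$$\mathbb E\big[e^{\lambda Z_j(i,z)}\mid\mathcal F_{(i-2)s_j}\big]\le s_j^3e^{\lambda^2\sigma_j^2}.$$

Fix a sequence $(z_i)$. Iterate this bound over even and odd $i$ separately, and combine the two by Cauchy–Schwarz:
$$\mathbb E\exp\Big(\lambda\sum_iZ_j(i,z_i)\Big)\le\big(s_j^3e^{4\lambda^2\sigma_j^2}\big)^{N_j/2}. \tag{5.2}$$
This also holds for $j=J$, because $N_J\le2$ and no conditioning is then needed.

If $z_i=x_{2^ji}$ comes from an admissible sequence, then $z_0=0$ and $\sum_i|z_{i+1}-z_i|\le2s_jN_j$. The number of such sequences $(z_i)$ is at most
$$e^{2N_j}\Big(\sum_{d\in\mathbb Z}e^{-|d|/s_j}\Big)^{N_j}\le(Cs_j)^{N_j}.$$
By (5.2), the exponential Chebyshev inequality and a union bound, outside an event of probability $e^{-\sqrt n}$ every admissible sequence satisfies
$$\sum_iZ_j(i,x_{2^ji})\le C\sigma_j\big(N_j^2\log s_j+N_j\sqrt n\big)^{1/2}. \tag{5.3}$$

**3. Summation over scales.** Suppose that (5.3) holds for all $j\le J$, and fix an admissible sequence. Since $2^J\le n$,
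$$\frac1n\sum_{j\le J}2^j\sum_iZ_j(i,x_{2^ji})\le CL^{-1/8}\sum_{j\le J}\Big(2^{-j/4}\sqrt{\log s_j}+2^{j/4}n^{-1/4}\Big)\le CL^{-1/8}\sqrt{\log L}. \tag{5.4}$$

Call $k$ *exceptional* if $|x_k-x_{2^j\lfloor k/2^j\rfloor}|>s_j^2$ for some $j\le J$. For a given $j$, admissibility allows this for at most $2nL/s_j^2$ values of $\lfloor k/2^j\rfloor$, hence for at most $2n/s_j$ indices $k$. So at most $4n/L$ indices are exceptional.

If $k$ is not exceptional and $(x_k,k)$ is bad, then $s_j^2+9L\le2s_j^2$ gives
$$\sum_{j\le J}Z_j\big(\lfloor k/2^j\rfloor,\,x_{2^j\lfloor k/2^j\rfloor}\big)>\delta .$$
By (5.4), the proportion of bad indices is thus at most $4/L+CL^{-1/40}\sqrt{\log L}$. This is at most $\varepsilon$ for large $L$. ∎

### 5.2 Concentration in a good environment

**Proposition 5.2.** *Let $\rho\in[0,1]$ and $\varepsilon>0$. For every sufficiently large $L$ there are $c,C$ such that, for all $n$ and all $\rho'$ with $|\rho'-\rho|\le\delta$,*
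$$\mathbb P_{\rho'}\big(|X_{nL}-v(\rho)nL|>4\varepsilon nL,\ G_n\big)\le Ce^{-cn}.$$
*Here $G_n$ is the event of Lemma 5.1 at density $\rho'$.*

*Proof.* Write $v=v(\rho)$. We first show that, for large $L$,
$$|q_\tau*\eta-\rho|\le2\delta\text{ on }[-9L,9L]\quad\Longrightarrow\quad|\mathbb E^\eta X_L-vL|\le\varepsilon L. \tag{5.5}$$
By (F4) only the lower bound needs proof, and it is trivial for $\rho=0$.

For $\rho>0$, apply Lemma 4.2 with $R=3L$ and density $\rho-3\delta$, noting that $\delta=\tau^{-0.2}$. Let $X'$ be the trajectory from $(-\lceil4\tau\rceil,2\tau)$ in the environment $\zeta$, with the same rings as $X$. Up to a negligible probability, $X_{2\tau}\ge X'_{2\tau}$, and until time $L$ the trajectory $X'$ stays in the region where $\xi\ge\zeta$. Then $X_L\ge X'_L$ by (F1). Hence
$$\mathbb E^\eta X_L\ge\mathbb E_{\rho-3\delta}X_{L-2\tau}-4\tau-2\ge\mathbb E_{\rho-3\delta}X_L-7\tau .$$
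Proposition 4.5 with $a=1/11$ now gives (5.5).

Put $d_k=\mathbb E_{\rho'}[X_{(k+1)L}-X_{kL}\mid\mathcal F_{kL}]$. Always $|d_k|\le L$. If $(X_{kL},k)$ is not bad, then $|d_k-vL|\le\varepsilon L$ by (5.5) and the Markov property. By (F2), $(X_{kL})_{k\le n}$ is admissible outside an event of probability $e^{-nL/4}$. If it is admissible and $G_n$ occurs, then
$$\Big|\sum_{k<n}d_k-vnL\Big|\le3\varepsilon nL .$$

Finally, $X_{nL}-\sum_{k<n}d_k$ is a martingale. Each increment is bounded in absolute value by $L$ plus a Poisson$(L)$ variable independent of the past. Its conditional moment generating function is therefore at most $e^{C(L)\lambda^2}$ for $|\lambda|\le1$. So the martingale exceeds $\varepsilon nL$ in absolute value with probability at most $2e^{-cn}$. ∎

### 5.3 Conclusion

Fix $\rho$ and $\varepsilon$, and take $L$ large enough for Lemma 5.1 and Proposition 5.2. Put $v=v(\rho)$ and
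$$E_n=\{|X_{nL}-vnL|>4\varepsilon nL\}.$$
If $|X_t-vt|>5\varepsilon t$ for some $t\in[nL,(n+1)L]$, then either $E_n$ occurs or $X$ makes more than $(\varepsilon n-1)L$ jumps in that time interval. The latter has probability at most $Ce^{-cn}$ under both the annealed and the quenched law. So it suffices to estimate $E_n$.

**Proof of Theorem 1.1.** Lemma 5.1 and Proposition 5.2 give
$$\mathbb P_{\rho'}(E_n)\le(1+\log_2n)e^{-\sqrt n}+Ce^{-cn}\qquad\text{for }|\rho'-\rho|\le\delta. \tag{5.6}$$
With $\rho'=\rho$, the Borel–Cantelli lemma yields the strong law. For general $\rho'$, (5.6) and Proposition 2.4 give $|v(\rho')-v(\rho)|\le4\varepsilon$, so $v$ is continuous. Monotonicity follows from (F1). At $\rho=0$ and $\rho=1$ the walk is homogeneous, which gives the boundary values. ∎

**Proof of Theorem 1.3.** The event $G_n$ depends only on $\xi$, and almost surely occurs for all large $n$. Proposition 5.2 says that $\mathbb E_\rho[1_{G_n}P^\xi(E_n)]\le Ce^{-cn}$. By Markov's inequality and the Borel–Cantelli lemma, almost surely $P^\xi(E_n)\le e^{-cn/2}$ for all large $n$. Hence
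$$\limsup_{t\to\infty}\frac1t\log P^\xi\big(|t^{-1}X_t-v|>5\varepsilon\big)<0\qquad\text{a.s.}$$

Since $\varepsilon$ is arbitrary, the lower bound in the quenched LDP gives $I^{\rm que}(\theta)>0$ for $\theta\ne v$. The upper bound, applied to $[v-5\varepsilon,v+5\varepsilon]$, and the continuity of $I^{\rm que}$ give $I^{\rm que}(v)=0$. ∎

**Proof of Theorem 1.4.** Part (a) follows from (5.6) with $\rho'=\rho$ and $n=\lfloor t/L\rfloor$. In part (b), the upper bound follows from (a), and the lower bound from Lemma 3.2. ∎
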